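\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[3]

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathsf{Hilb}^n(\mathbb{C}^2)}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Part}{\mathsf{Part}}
\newcommand{\Crit}{\mathsf{Crit}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sK}{\mathsf{K}}

\begin{document}
\setcounter{section}{-1}

\title{Gromov-Witten theory of $\mathsf{Hilb}^n(\mathbb{C}^2)$ in all genera}
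\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an exact formula for the equivariant Gromov-Witten theory of $\Hilb$ in every genus and with arbitrary insertions. The formula is a finite sum over stable graphs and over the critical points of an explicit function of Selberg type in $n$ variables. The main step is a closed evaluation of the $\sR$-matrix as a stationary phase expansion. In genus 1, we obtain a formula for every 1-point series, with no nondegeneracy hypothesis. As an application, we show that, in all genera, poles in $q$ occur only where $-q$ is a root of unity of order at most $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hilbert schemes}
Let $\mathsf{T}=(\CC^*)^2$ act on $\CC^2$ with tangent weights $t_1,t_2$ at the origin. For $n\geq 1$, let $V$ be the $\mathsf{T}$-equivariant cohomology of the Hilbert scheme $\Hilb$ with coefficients extended to $\QQ(t_1,t_2)$. We identify $V$ with the degree $n$ part of Fock space as in \cite{OP}. The Nakajima basis and the pairing are
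\[
|\mu\rangle=\frac{1}{\zz(\mu)}\prod_i\alpha_{-\mu_i}\,v_\emptyset\,,\qquad
\langle\mu|\nu\rangle=\frac{\delta_{\mu\nu}}{\mathsf{g}^\mu}\,,\qquad
\mathsf{g}^\mu=(-1)^{n-\ell(\mu)}(t_1t_2)^{\ell(\mu)}\zz(\mu)\,.
\]
Here $\mu,\nu\in\Part(n)$ are partitions of $n$, $\zz(\mu)=|\mathrm{Aut}(\mu)|\prod_i\mu_i$, and $[\alpha_k,\alpha_l]=k\delta_{k+l,0}$. The unit is $|1^n\rangle$. The first Chern class of the tautological bundle is $D=-|2,1^{n-2}\rangle$ (and $D=0$ for $n=1$).

\subsection{Quantum cohomology}
A curve class $\beta$ is weighted by $q^{d}$, where $d=\int_\beta D$. We use throughout the abbreviations
\[
p=-q\,,\qquad \hbar=t_1+t_2\,,\qquad \KK=\QQ(t_1,t_2,q)\,,\qquad \partial=q\frac{\partial}{\partial q}=p\frac{\partial}{\partial p}\,.
\]
Okounkov and Pandharipande \cite{OP} proved that the small quantum product $\star$ is defined over $\KK$ and that $D\,\star$ is the operator
\begin{equation}\label{MD}
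\mathsf{M}_D=-\hbar\sum_{k>0}\mathsf{d}_k\,\alpha_{-k}\alpha_k
+\frac12\sum_{k,l>0}\big(t_1t_2\,\alpha_{-k}\alpha_{-l}\alpha_{k+l}-\alpha_{-k-l}\alpha_k\alpha_l\big)\,,
\end{equation}
where $\mathsf{d}_k=\frac k2\frac{1+p^k}{1-p^k}-\frac12\frac{1+p}{1-p}$. They also proved that $\mathsf{M}_D$ has distinct eigenvalues over $\overline{\KK}$.

\subsection{Higher genus}
For $2g-2+r>0$, let $\rho$ be the forgetful map to $\Mbar_{g,r}$. We study the classes
\[
\Omega_{g,r}(\mu^1,\ldots,\mu^r)=\sum_{d\geq0}q^d\,\rho_*\Big(\prod_{i=1}^r\mathrm{ev}_i^*|\mu^i\rangle\cap\big[\Mbar_{g,r}(\Hilb,d)\big]^{vir}\Big)
\]
in $H^*(\Mbar_{g,r})\otimes\QQ(t_1,t_2)[[q]]$. Their integrals are the series $\langle\mu^1,\ldots,\mu^r\rangle_g$.

By Pandharipande and Tseng \cite{PT}, the classes $\Omega_{g,r}$ are governed by an $\sR$-matrix which is characterized by a differential equation in $q$ and its value at $q=0$. The characterization does not solve the equation. The following evaluation for all $n$ was found by a different, geometric, method in \cite{ILPT}.

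\vspace{8pt}
\noindent{\bf Theorem A} (Iribar L\'opez-Pandharipande-Tseng). {\em Let $\mathsf{Tr}_k$ be the trace of $\hbar^{-1}\mathsf{M}_D$ on the cohomology of $\mathsf{Hilb}^k(\CC^2)$. Then}
\[
\langle D\rangle_1=-\frac{\hbar^2}{24\,t_1t_2}\Big(\mathsf{Tr}_n+\sum_{k=2}^{n-1}\sigma_{-1}(n-k)\,\mathsf{Tr}_k\Big)\,.
\]

The other genus 1 series are shown in \cite{ILPT} to be reconstructible from $\langle D\rangle_1$ and $\mathsf{M}_D$ provided a Wronskian is nonzero, and they are tabulated for $n\leq5$. Tseng and Yan \cite{TY} extended Theorem A and the conditional reconstruction to framed sheaves of higher rank. Two questions raised in \cite{ILPT} are whether the 1-point series $\langle\mu\rangle_1$ have further structure and whether the theory can be calculated exactly in all genera. We answer both by a formula valid for all $n$, all $g$, and all insertions.

\subsection{The mirror}
Let $U\subset\mathbb{A}^n_\KK$ be the complement of the hyperplanes
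\[
y_a=0\,,\qquad y_a=1\,,\qquad y_a=y_b\,,\qquad y_a=py_b\qquad(a\neq b)\,.
\]
The {\em master function} is
\begin{equation}\label{W}
W=\sum_{a=1}^n\big(t_1\log y_a-\hbar\log(1-y_a)\big)+\hbar\sum_{a<b}\log\frac{p\,(y_a-y_b)^2}{(y_a-py_b)(y_b-py_a)}\,.
\end{equation}
Only its derivatives will be used, and these are regular functions on $U$. Let $\theta_a=y_a\frac{\partial}{\partial y_a}$, and define
\[
H=\big(-\theta_a\theta_bW\big)_{a,b}\,,\qquad\Delta=\hbar^n\det H\,.
\]
Let $\Crit$ be the set of $S_n$-orbits of solutions of $\theta_1W=\cdots=\theta_nW=0$ in $U(\overline{\KK})$.

Let $C_\mu\subset S_n$ be the conjugacy class of cycle type $\mu$. We attach to $|\mu\rangle$ the symmetric function
\begin{equation}\label{fmu}
f_\mu=\hbar^{\,n-\ell(\mu)}\prod_i(1-p^{\mu_i})\sum_{\sigma\in C_\mu}\ \prod_{a=1}^n\frac{y_a}{y_a-py_{\sigma(a)}}\,,
\end{equation}
and we extend the assignment linearly to $\gamma\mapsto f_\gamma$. For example, $f_{(1^n)}=1$ and $f_D=-\partial W$.

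\begin{thm}\label{T1}
The set $\Crit$ has exactly $|\Part(n)|$ elements, and $\Delta$ is nonzero at each of them. The map $\gamma\mapsto f_\gamma$ is an isomorphism from $(V\otimes\overline{\KK},\star)$ to the algebra of functions on $\Crit$, and
\[
\langle\gamma|\gamma'\rangle=\sum_{y\in\Crit}\frac{f_\gamma(y)f_{\gamma'}(y)}{\Delta(y)}\,.
\]
\end{thm}

\subsection{The formula in all genera}
Let $y$ be a nondegenerate critical point of $W$, and let $(H^{ab})$ be the inverse of $H(y)$. Write $ye^\xi=(y_ae^{\xi_a})_a$, and let $W_{\geq3}(\xi)$ be the Taylor series of $W(ye^\xi)$ with the terms of degree at most 2 removed. The normalized stationary phase expansion of $\int f\,e^{W/z}\prod_a dy_a/y_a$ at $y$ is
\begin{equation}\label{J}
\sJ_y(f;z)=\sum_{k\geq0}z^k\sum_{j=0}^{2k}\frac{1}{2^{k+j}(k+j)!\,j!}\Big(\sum_{a,b}H^{ab}\frac{\partial^2}{\partial\xi_a\partial\xi_b}\Big)^{k+j}\Big(f(ye^\xi)\,W_{\geq3}(\xi)^j\Big)\Big|_{\xi=0}\,.
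\end{equation}
We correct it by a power of the Stirling series:
\[
\sI_y(f;z)=\sS(z/\hbar)^n\,\sJ_y(f;z)\,,\qquad
\sS(x)=\exp\Big(\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}x^{2k-1}\Big)\,.
\]
For symmetric $f$, the result depends only on the orbit of $y$. For $y,y'\in\Crit$, define $\mathsf{b}_k(y)$ and $\mathsf{E}_{y,y'}$ by
\begin{align*}
\sum_{k\geq1}\mathsf{b}_k(y)z^k&=\log\sI_y(1;z)\,,\\
\mathsf{E}_{y,y'}(z,z')&=\frac{1}{z+z'}\Big(\delta_{y,y'}\Delta(y)-\sum_{\nu\in\Part(n)}\mathsf{g}^\nu\,\sI_y(f_\nu;z)\,\sI_{y'}(f_\nu;z')\Big)\,.
\end{align*}
Our main result is the following.

\begin{thm}\label{T2}
The series $\mathsf{E}_{y,y'}$ is a power series in $z,z'$. For all $n\geq1$, $2g-2+r>0$, and $\mu^1,\ldots,\mu^r\in\Part(n)$, the class $\Omega_{g,r}(\mu^1,\ldots,\mu^r)$ equals
\begin{multline}\label{main}
\sum_{\Gamma}\ \sum_{y:\mathrm{V}(\Gamma)\to\Crit}\frac{1}{|\mathrm{Aut}\,\Gamma|}\ \iota_{\Gamma*}\bigg[\prod_{v}\Delta(y_v)^{g(v)-1}\exp\Big(-\sum_{k\geq1}\mathsf{b}_k(y_v)\kappa_k[v]\Big)\\
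\cdot\prod_{i=1}^r\sI_{y_{v(i)}}(f_{\mu^i};\psi_i)\prod_{e=(h,h')}\mathsf{E}_{y_{v(h)},y_{v(h')}}(\psi_h,\psi_{h'})\bigg]\,.
\end{multline}
Here $\Gamma$ runs over the stable graphs of genus $g$ with $r$ legs, $\iota_\Gamma$ is the gluing map, and the products are over the vertices, legs, and edges of $\Gamma$.
\end{thm}

Formula \eqref{main} is a finite expression in the derivatives of \eqref{W} and \eqref{fmu}. It involves no recursion, integration, or expansion in $q$. It is invariant under $\mathrm{Gal}(\overline{\KK}/\KK)$, so it is a rational function of $t_1,t_2,q$. Equality with $\Omega_{g,r}$ refers to its expansion at $q=0$. By the correspondences of \cite{PT}, the formula also evaluates the theories of the orbifold $\mathsf{Sym}^n(\CC^2)$ and of the universal local curve over $\Mbar_{g,r}$.

\subsection{Genus 1}
Write $f_a=\theta_af$, $f_{ab}=\theta_a\theta_bf$, and similarly for $W$. Summing over repeated indices, define
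\begin{align*}
\mathcal{L}f&=\tfrac12H^{ab}f_{ab}+\tfrac12H^{ab}H^{cd}W_{abc}f_d\,,\\
\mathsf{a}&=\tfrac18H^{ab}H^{cd}W_{abcd}+\big(\tfrac18H^{ab}H^{cd}H^{ij}+\tfrac1{12}H^{ad}H^{bi}H^{cj}\big)W_{abc}W_{dij}\,,\\
\mathsf{r}&=\frac{n}{12\hbar}+\mathsf{a}+\frac1\Delta\sum_{\nu\in\Part(n)}\mathsf{g}^\nu f_\nu\,\mathcal{L}f_\nu\,.
\end{align*}

\begin{thm}\label{T3}
For all $n\geq1$ and all $\mu\in\Part(n)$, we have
\[
\langle\mu\rangle_1=\sum_{y\in\Crit}\Big(\frac1{24}\,\mathcal{L}f_\mu-\frac12\,\mathsf{r}\,f_\mu\Big)(y)\,.
\]
\end{thm}

By Theorem \ref{T1}, the right side is the trace of quantum multiplication by an explicit class. Theorem A is a more elementary expression for the insertion $D$. We do not use Theorem A, and we do not claim that the sum simplifies in the same way for other insertions.

\subsection{Poles}
Rationality in $q$ is due to \cite{PT} (see the correction noted in \cite{ILPT}). Theorem \ref{T2} gives another proof and also locates the poles.

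\begin{thm}\label{T4}
The classes $\Omega_{g,r}(\mu^1,\ldots,\mu^r)$ have coefficients in the ring
\[
\QQ\Big[t_1^{\pm1},\,t_2^{\pm1},\,q,\,\frac{1}{1-(-q)},\ldots,\frac{1}{1-(-q)^n}\Big]\,.
\]
\end{thm}

For stable pairs on a fixed local curve, a pole restriction of this kind was proven by Schimpf \cite{Sch}.

\subsection{Proof strategy}
We show that the series $\sI_y(f_\mu;z)$ are the entries of the $\sR$-matrix. In Section \ref{sQDE}, we prove that they satisfy the quantum differential equation. In Section \ref{sZero}, we construct a critical point for every partition and evaluate the expansion at $q=0$ by a Selberg type integral. In Section \ref{sComplete}, we show that there are no other critical points. The theorems are deduced in Section \ref{sProofs}.

The principle that an $\sR$-matrix is the stationary phase expansion of a mirror is due to Givental \cite{G1,G2}. The shape of $W$ is suggested by the self-duality of $\Hilb$ under 3d mirror symmetry \cite{KZ} and by the rule of Smirnov and Varchenko \cite{SmV} for reading a superpotential from a mirror quiver. No result on 3d mirror symmetry is used. The critical equations of $W$ are of Gaudin type, and differ from the Bethe equations for Chern roots used in \cite{Sch}. Section \ref{sZero} rests on the hook product formula of Adachi and Okada \cite{Ok}, see also \cite{DS}. Section \ref{sComplete} adapts the methods of Schechtman and Varchenko \cite{SV} and Mukhin and Varchenko \cite{MV}.

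\section{The $\sR$-matrix and stationary phase}

\subsection{Fixed points}
The $\mathsf{T}$-fixed points of $\Hilb$ are indexed by $\lambda\in\Part(n)$. A box $v=(i,j)$ of $\lambda$, where $1\leq j\leq\lambda_i$, has content $\cc(v)=j-i$, arm length $a_v$, and leg length $l_v$. The tangent weights at $\lambda$ are
\[
w_v=(a_v+1)t_1-l_vt_2\,,\qquad w'_v=\hbar-w_v\qquad(v\in\lambda)\,.
\]
The fixed point classes are Jack polynomials \cite{OP}. The specialization formula \cite[VI (10.25)]{Mac} for Jack polynomials takes the form
\begin{equation}\label{chern}
\sum_{\mu\in\Part(n)}m^{\ell(\mu)}\,|\mu\rangle\big|_\lambda=\prod_{(i,j)\in\lambda}\big(m+(j-1)t_1+(i-1)t_2\big)\,.
\end{equation}

The fixed point idempotents of $V$ lift uniquely to idempotents $\epsilon_\lambda$ of the quantum product over $\QQ(t_1,t_2)[[q]]$. Let
\[
D\star\epsilon_\lambda=e_\lambda\epsilon_\lambda\,,\qquad\Delta_\lambda=\langle\epsilon_\lambda|\epsilon_\lambda\rangle^{-1}\,.
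\]
Then $\Delta_\lambda|_{q=0}=\prod_vw_vw'_v$. The series $e_\lambda$ are distinct, but their constant terms need not be.

\subsection{The $\sR$-matrix}
We use the following form of the reconstruction \cite{G2,Tel} of the theory, see \cite[Theorem 1]{PT}.

\vspace{8pt}
\noindent{\bf Theorem B} (Givental, Teleman, Pandharipande-Tseng). {\em There is a symplectic series of operators $\sR(z)=\mathsf{Id}+O(z)$ over $\QQ(t_1,t_2)[[q]]$ whose components, defined by $\sR(z)\gamma=\sum_\lambda\sR_\lambda(\gamma;z)\,\epsilon_\lambda$, have the following properties.
\begin{enumerate}
\item[(i)] The class $\Omega_{g,r}$ is given by \eqref{main} after replacing $\Crit$, $\Delta(y)$, and $\sI_y(f_\gamma;z)$ everywhere by $\Part(n)$, $\Delta_\lambda$, and $\sR_\lambda(\gamma;z)$.
\item[(ii)] For $\gamma\in V$, we have $\big(e_\lambda-z\partial+\frac z2\,\partial\log\Delta_\lambda\big)\sR_\lambda(\gamma;z)=\sR_\lambda(D\star\gamma;z)$.
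\item[(iii)] At $q=0$, we have $\sR_\lambda(\gamma;z)=\gamma|_\lambda\cdot\prod_{v\in\lambda}\sS(z/w_v)\,\sS(z/w'_v)$.
\end{enumerate}}
\vspace{4pt}

Our $\sR$ is the operator placed on the legs, denoted $R^{-1}$ in \cite{PPZ}. In (i), the translation by $z(1-\sR(z)1)$ has been written in the usual way as an exponential of $\kappa$ classes. Property (ii) is the flatness equation in the direction $D$, combined with the divisor equation. Property (iii) is Mumford's formula \cite{Mum} applied to the degree 0 classes $\prod_we(\mathbb{E}^\vee\otimes w)/w$.

\subsection{Stationary phase}
Suppose that $W$ is real and $H(y)$ is positive definite. By Laplace's method, the integral of $fe^{W/z}\prod_ady_a/|y_a|$ over a small neighborhood of $y$ has the asymptotic expansion
\[
e^{W(y)/z}\,(2\pi z)^{n/2}\,\det H(y)^{-1/2}\,\sJ_y(f;z)\qquad(z\to0^+)\,.
\]
Integration by parts and differentiation with respect to $p$ give
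\begin{gather}
\sJ_y\big(z\theta_af+f\,\theta_aW\big)=0\,,\label{exact}\\
\Big((\partial W)(y)+z\partial-\frac z2\,\partial\log\Delta(y)\Big)\sJ_y(f)=\sJ_y\big(z\partial f+f\,\partial W\big)\,.\label{GM}
\end{gather}
On the left side of \eqref{GM}, the critical point $y$ varies with $p$. In each order of $z$, these are universal rational identities in finitely many Taylor coefficients of $f$ and $W$. They therefore hold at every nondegenerate critical point, over any differential field of characteristic 0.

\section{The quantum differential equation}\label{sQDE}

\subsection{Overview}
Write $f\equiv f'$ if $f-f'=\sum_a(z\theta_ag_a+g_a\theta_aW)$ for regular functions $g_a$ on $U$. Our goal here is the following result.

\begin{prop}\label{PQDE}
For all $\gamma\in V$, we have $z\partial f_\gamma+f_\gamma\,\partial W\equiv-f_{D\star\gamma}$.
\end{prop}

The proof applies well chosen vector fields to $W$. The terms of \eqref{MD} arise from cutting and joining the cycles of the permutations in \eqref{fmu}.

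\subsection{Traces}
We set
\[
G_{ab}=\frac{y_a}{y_a-py_b}\,,\qquad x_a=t_1+\frac{\hbar\,y_a}{1-y_a}\,.
\]
For $\sigma$ of cycle type $\mu$, let
\[
G_\sigma=\prod_aG_{a\sigma(a)}\,,\qquad N_\sigma=\prod_i(1-p^{\mu_i})\,,\qquad\phi_\sigma=N_\sigma G_\sigma\,.
\]
Introduce commuting variables $u_1,\ldots,u_n$ with $u_a^2=0$, and let $[A]$ denote the coefficient of $u_1\cdots u_n$ in $A$. Define the matrices\footnote{The matrix $L$ has the shape of the Lax matrix of Ruijsenaars and Schneider \cite{RS}.}
\[
L=(u_aG_{ab})\,,\qquad Y=\mathrm{diag}(y_a)\,,\qquad X=\mathrm{diag}(x_a)\,,\qquad\tL=pY^{-1}LY\,.
\]
Closed paths with a repeated index do not contribute to $\tr L^k$, and every $k$-cycle contributes $k$ times. With $P_k=(1-p^k)\tr L^k$ and $P_\mu=\prod_iP_{\mu_i}$, we therefore have
\[
\sum_{\sigma\in C_\mu}\phi_\sigma=\frac{[P_\mu]}{\zz(\mu)}\,.
\]
So $f_\gamma$ is obtained by substituting $\alpha_{-k}=\hbar^{k-1}P_k$ and applying $[\ \cdot\ ]$.

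Viewing the $P_k$ as independent variables, let $\mathsf{D}_k=k\frac{\partial}{\partial P_k}$. Under the substitution, \eqref{MD} becomes
\begin{equation}\label{MDP}
-\mathsf{M}_D=\hbar\sum_k\mathsf{d}_kP_k\mathsf{D}_k+\hbar\,\mathsf{Join}-\frac{t_1t_2}{\hbar}\,\mathsf{Cut}\,,
\end{equation}
where
\[
\mathsf{Join}=\frac12\sum_{i,j}P_{i+j}\mathsf{D}_i\mathsf{D}_j\,,\qquad\mathsf{Cut}=\sum_kQ_k\mathsf{D}_k\,,\qquad Q_k=\frac12\sum_{i+j=k}P_iP_j\,.
\]
In sums over $i+j=k$, we always take $i,j\geq1$. The operator $\mathsf{Join}+\mathsf{Cut}$ is multiplication by the sum of all transpositions when the class sum of $C_\mu$ is identified with $P_\mu/\zz(\mu)$.

The $(a,b)$ entry of $L-\tL$ is $u_a$. Hence
\[
\Pi=\sum_{i\geq1}w^i(L^i-\tL^i)=w\,(1-wL)^{-1}(L-\tL)(1-w\tL)^{-1}
\]
is a column times a row, and $\tr(\Xi\Pi\Xi'\Pi)=\tr(\Xi\Pi)\tr(\Xi'\Pi)$. For diagonal $\Xi$ and $\Xi'$, the coefficient of $w^k$ reads
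\begin{equation}\label{rank1}
\sum_{i+j=k}\tr\big(\Xi(L^i-\tL^i)\,\Xi'(L^j-\tL^j)\big)=\sum_{i+j=k}(1-p^i)(1-p^j)\tr(\Xi L^i)\tr(\Xi'L^j)\,.
\end{equation}
Define
\[
T_k(\Xi)=\sum_{j=1}^k\tr(\Xi\tL^jL^{k-j})\,,\qquad Z_k=\sum_{i+j=k}\tr(\tL^jL^i)\,.
\]
The case $\Xi=\Xi'=1$ of \eqref{rank1} yields
\begin{equation}\label{Zk}
Z_k=\frac{(k-1)(1+p^k)}{2}\tr L^k-Q_k\,,\qquad
T_k(1)=\Big(\frac k2\,\frac{1+p^k}{1-p^k}-\frac12\Big)P_k-Q_k\,.
\end{equation}

\subsection{Cross-ratios}
Fix $\sigma\in S_n$. For $a\neq b$, let $\tau=(ab)$ and
\[
\chi_{ab}=\frac{(y_a-y_b)(py_{\sigma a}-py_{\sigma b})}{(y_a-py_{\sigma b})(py_{\sigma a}-y_b)}\,.
\]
The $2\times2$ Cauchy identity says
\begin{equation}\label{cauchy}
(1-\chi_{ab})\,G_\sigma=G_{\sigma\tau}\,.
\end{equation}
Up to a constant, we have
\begin{equation}\label{Wchi}
W=\sum_a\big(t_1\log y_a-\hbar\log(1-y_a)\big)+\hbar\log\big((1-p)^nG_\sigma\big)+\hbar\sum_{a<b}\log\chi_{ab}\,.
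\end{equation}

\begin{lem}\label{Lflow}
For $\mu\in\Part(n)$, we have
\[
(z\partial+\partial W)[P_\mu]\equiv\Big[\Big(\hbar\sum_k\mathsf{d}_kP_k\mathsf{D}_k+\hbar\,\mathsf{Join}+\sum_kT_k(X)\mathsf{D}_k\Big)P_\mu\Big]\,.
\]
\end{lem}

\begin{proof}
Consider the vector field $\mathsf{v}=\partial+\sum_a\dot y_a\frac{\partial}{\partial y_a}$ given by
\[
\dot y_a=\sum_{j\geq1}p^jy_{\sigma^ja}=\frac{1}{1-p^k}\sum_{j=1}^kp^jy_{\sigma^ja}\,,
\]
where $k$ is the length of the cycle of $\sigma$ through $a$. It annihilates every $y_a-py_{\sigma a}$. Hence
\[
\mathsf{v}\log G_\sigma=\sum_a\frac{\dot y_a}{y_a}\,,\qquad\mathsf{v}\log N_\sigma=-\sum_a\frac{\partial\dot y_a}{\partial y_a}\,.
\]
These equations give $\partial\phi_\sigma+\sum_a\theta_a(\phi_\sigma\dot y_a/y_a)=0$. Using \eqref{Wchi}, we obtain
\begin{equation}\label{vW}
(z\partial+\partial W)\phi_\sigma\equiv\phi_\sigma\,\mathsf{v}(W)=\phi_\sigma\Big(\sum_a(x_a+\hbar)\frac{\dot y_a}{y_a}-\frac{\hbar\,np}{1-p}+\hbar\sum_{a<b}\mathsf{v}\log\chi_{ab}\Big)\,.
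\end{equation}

We evaluate the last term. Since $\mathsf{v}(py_{\sigma a})=\dot y_a$, differentiation gives
\[
\mathsf{v}\log\chi_{ab}=(1-\chi_{ab})(\dot y_a-\dot y_b)\Big(\frac{1}{y_a-y_b}+\frac{1}{py_{\sigma a}-py_{\sigma b}}\Big)
=(1-\chi_{ab})\big(\delta^\sigma_{ab}+1+\delta^\sigma_{\sigma a,\sigma b}\big)\,,
\]
where $\delta^\sigma_{ab}=(\dot y_a-\dot y_b)/(y_a-y_b)$. By \eqref{cauchy} and $\sigma\,(ab)=(\sigma a\ \sigma b)\,\sigma$,
\[
G_\sigma\sum_{a<b}\mathsf{v}\log\chi_{ab}=\sum_{\tau=(ab)}\Big((1+\delta^\sigma_{ab})\,G_{\sigma\tau}+\delta^\sigma_{ab}\,G_{\tau\sigma}\Big)\,.
\]
Sum over $\sigma\in C_\mu$, and replace $\sigma$ by $\tau\sigma\tau$ in the second term. The factor multiplying $G_{\sigma\tau}$ becomes
\[
1+\delta^\sigma_{ab}+\delta^{\tau\sigma\tau}_{ab}=1+\frac{1}{y_a-y_b}\sum_{j\geq1}p^j\Big((y_{\sigma^ja}-y_{\tau\sigma^ja})-(y_{\sigma^jb}-y_{\tau\sigma^jb})\Big)\,.
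\]
A difference $y_c-y_{\tau c}$ vanishes unless $c\in\{a,b\}$. If $a$ and $b$ lie in different cycles of lengths $k$ and $l$, the factor is
\[
1+\frac{p^k}{1-p^k}+\frac{p^l}{1-p^l}=\frac{1-p^{k+l}}{(1-p^k)(1-p^l)}\,.
\]
If they cut one cycle into arcs of lengths $k$ and $l$, it is
\[
1+\frac{2p^{k+l}-p^k-p^l}{1-p^{k+l}}=\frac{(1-p^k)(1-p^l)}{1-p^{k+l}}\,.
\]
In both cases, the factor equals $N_{\sigma\tau}/N_\sigma$. The last term of \eqref{vW} thus contributes
\[
\hbar\sum_{\sigma\in C_\mu}\sum_\tau\phi_{\sigma\tau}=\frac{\hbar}{\zz(\mu)}\big[(\mathsf{Join}+\mathsf{Cut})P_\mu\big]\,.
\]

Since $(\tL^j)_{ab}=p^j(L^j)_{ab}\,y_b/y_a$, the first term of \eqref{vW} contributes
\[
\frac{1}{\zz(\mu)}\Big[\sum_k\big(T_k(X)+\hbar\,T_k(1)\big)\mathsf{D}_kP_\mu\Big]\,.
\]
In the middle term, $n$ acts as $\sum_kP_k\mathsf{D}_k$. After inserting \eqref{Zk}, the two occurrences of $\hbar\,\mathsf{Cut}$ cancel and the diagonal terms combine to $\hbar\,\mathsf{d}_k$.
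\end{proof}

\subsection{Scaling a cycle}
For $A$ and $A'$ homogeneous of degree $k$ in the variables $u_a$, write $A\sim A'$ if $[AP_\nu]\equiv[A'P_\nu]$ for all partitions $\nu$ of $n-k$. The relation is preserved by multiplication by any $P_j$.

\begin{lem}\label{Lward}
For $i,j\geq1$, we have
\[
\tr(XL^i)\sim0\,,\qquad\tr(XL^iXL^j)\sim\tr(XL^i)\tr(XL^j)+t_1t_2\tr L^{i+j}\,.
\]
\end{lem}

\begin{proof}
Let $c$ be a cycle of $\sigma$, and let $\mathsf{v}_c=\sum_{a\in c}\theta_a$. Then $\mathsf{v}_cG_\sigma=0$. So $g\,G_\sigma\mathsf{v}_c(W)\equiv0$ for every $g$ independent of the variables of $c$. Put $\mathsf{k}_{ab}=\frac12\frac{y_a+y_b}{y_a-y_b}$. For $a\in c$ and $b\notin c$, differentiation gives
\[
\mathsf{v}_c\log\chi_{ab}=(1-\chi_{ab})(\mathsf{k}_{ab}+\mathsf{k}_{\sigma a,\sigma b})\,,
\]
while the other cross-ratios are annihilated by $\mathsf{v}_c$. By \eqref{cauchy} and \eqref{Wchi},
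\begin{equation}\label{scale}
g\,G_\sigma\sum_{a\in c}x_a+\hbar\,g\sum_{a\in c,\,b\notin c}\mathsf{k}_{ab}\,(G_{\sigma\tau}+G_{\tau\sigma})\equiv0\,,\qquad\tau=(ab)\,.
\end{equation}

We sum \eqref{scale} over all ordered tuples $\mathbf{c}=(c,\ldots)$ of disjoint cycles of prescribed lengths covering $\{1,\ldots,n\}$. Here $\sigma$ is the product of the cycles, and $g=g(\mathbf{c})$. Apply the involution $(\mathbf{c},a,b)\mapsto(\tau\mathbf{c}\tau,b,a)$ to the terms containing $G_{\tau\sigma}$. The second part of \eqref{scale} then sums to
\begin{equation}\label{invol}
\hbar\sum_{\mathbf{c}}\sum_{a\in c,\,b\notin c}\mathsf{k}_{ab}\,G_{\sigma\tau}\big(g(\mathbf{c})-g(\tau\mathbf{c}\tau)\big)\,.
\end{equation}
For lengths $(i,\nu)$ and $g=1$, the sum \eqref{invol} vanishes, which proves the first relation.

Next, let $\mathbf{c}=(c,c',\ldots)$ have lengths $(i,j,\nu)$, and take $g=\sum_{b\in c'}x_b$. The difference in \eqref{invol} is $x_b-x_a$ if $b\in c'$, and is zero otherwise. From the definition of $x_a$,
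\[
\hbar\,\mathsf{k}_{ab}\,(x_b-x_a)=t_1t_2-x_ax_b+\frac{t_1-t_2}{2}(x_a+x_b)\,.
\]
Joining $c$ and $c'$ by $\tau$ is a bijection onto the $(i+j)$-cycles with marked points $a,b$ such that $b$ is $j$ steps after $a$. We conclude
\[
\tr(XL^i)\tr(XL^j)+t_1t_2\tr L^{i+j}-\tr(XL^iXL^j)+(t_1-t_2)\tr(XL^{i+j})\sim0\,.
\]
The last term is removed by the first relation.
\end{proof}

\subsection{Proof of Proposition \ref{PQDE}}
By \eqref{MDP} and Lemma \ref{Lflow}, we need only prove
\begin{equation}\label{goal}
T_k(X)\sim-\frac{t_1t_2}{\hbar}\,Q_k\,.
\end{equation}
All sums below are over $i+j=k$. Let
\[
A=\sum\tr(X\tL^jL^i)\,,\qquad A'=\sum\tr(XL^i\tL^j)\,,\qquad m_{ij}=\tr(XL^i)\tr(XL^j)\,.
\]
By Lemma \ref{Lward}, $T_k(X)=A+p^k\tr(XL^k)\sim A$. Equation \eqref{rank1} with $\Xi=X$ and $\Xi'=1$, together with Lemma \ref{Lward}, gives $A+A'\sim0$.

Since $X-t_1=Y(X+t_2)$, Lemma \ref{Lward} also gives
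\[
\tr\big((X-t_1)\tL^j(X+t_2)L^i\big)=p^j\tr\big((X+t_2)L^j(X-t_1)L^i\big)\sim p^jm_{ij}\,.
\]
Expanding the left side and summing, we find
\begin{equation}\label{mixed}
\sum\tr(X\tL^jXL^i)\sim\sum p^jm_{ij}-\hbar A+t_1t_2Z_k\,.
\end{equation}
Finally, \eqref{rank1} with $\Xi=\Xi'=X$ is
\[
(1+p^k)\sum\tr(XL^iXL^j)-2\sum\tr(X\tL^jXL^i)=\sum(1+p^k-2p^j)\,m_{ij}\,.
\]
Insert Lemma \ref{Lward} and \eqref{mixed}. The terms $m_{ij}$ cancel, leaving
\[
t_1t_2\big((k-1)(1+p^k)\tr L^k-2Z_k\big)+2\hbar A\sim0\,.
\]
By \eqref{Zk}, this is \eqref{goal}. \qed

\section{Critical points near $q=0$}\label{sZero}

\subsection{Overview}
Choose algebraically independent real values of $t_1,t_2$ satisfying
\[
0<t_1<-t_2\,.
\]
Then $\hbar<0$, and the choice defines an embedding $\KK\subset\RR((p))$.

\begin{prop}\label{Pzero}
Let $\hbar/t_1$ be sufficiently close to $0$. For every $\lambda\in\Part(n)$, there is a nondegenerate critical point $y^\lambda\in U(\RR((p)))$ with the following properties.
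\begin{enumerate}
\item[(i)] The orders in $p$ of the coordinates of $y^\lambda$ are the contents of the boxes of $\lambda$. The function $\Delta(y^\lambda)$ and the coefficients of all $\sI_{y^\lambda}(f_\mu;z)$ lie in $\RR[[p]]$.
\item[(ii)] At $p=0$, we have
\[
\Delta(y^\lambda)=\prod_{v\in\lambda}w_vw'_v\,,\qquad\sI_{y^\lambda}(1;z)=\prod_{v\in\lambda}\sS(z/w_v)\,\sS(z/w'_v)\,.
\]
\item[(iii)] If $\nu\in\Part(n)$ satisfies $f_\mu(y^\lambda)|_{p=0}=|\mu\rangle\big|_\nu$ for all $\mu$, then $\nu=\lambda$.
\end{enumerate}
\end{prop}

\subsection{The limit of $W$}
Index the variables by the boxes of $\lambda$, and substitute
\[
y_v=p^{\cc(v)}\eta_v\,,\qquad\eta_v=e^{-\xi_v}\,.
\]
Write $u<v$ if $u\neq v$ lies weakly above and weakly to the left of $v$. Let $I_r$ be the diagonal of boxes of content $r$. Any two boxes of $I_r\cup I_{r+1}$ are comparable. On the convex cone
\[
\mathcal{C}=\big\{\,\xi\in\RR_{>0}^\lambda\ :\ \xi_u<\xi_v\text{ whenever }u<v\,\big\}\,,
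\]
consider the positive function
\[
F=\prod_{v\in I_0}(1-\eta_v)\prod_{\substack{u<v\\|\cc(u)-\cc(v)|=1}}\Big(1-\frac{\eta_v}{\eta_u}\Big)\prod_{\substack{u<v\\\cc(u)=\cc(v)}}\Big(1-\frac{\eta_v}{\eta_u}\Big)^{-2}\,.
\]
Let $s_r=-t_2$ if the last box of $I_r$ has a box of $\lambda$ directly below it, and let $s_r=t_1$ otherwise. All $s_r$ are positive.

\begin{lem}\label{Llimit}
Up to terms independent of $\xi$, the function $W$ is analytic near $\{p=0\}\times\mathcal{C}$, with restriction
\[
W_\lambda=-\sum_vs_{\cc(v)}\xi_v-\hbar\log F\,.
\]
The functions $f_\mu$ are analytic there as well. The sum of $s_{\cc(u)}$ over the boxes $u$ in the hook of $v$ is $w_v$.
\end{lem}

\begin{proof}
Consider the argument of the logarithm in \eqref{W} for a pair $a,b$, up to sign and powers of $p$. As $p\to0$, it tends to $(\eta_a-\eta_b)^2/\eta_a\eta_b$ if $\cc(b)=\cc(a)$, to $(1-\eta_b/\eta_a)^{-1}$ if $\cc(b)=\cc(a)+1$, and to 1 if $\cc(b)\geq\cc(a)+2$. The term $\log(1-y_v)$ tends to $0$, $\log(1-\eta_v)$, or $\log\eta_v$ for positive, zero, or negative content respectively. After extracting $-\hbar\log F$, the coefficient of $\log\eta_v$ for $v\in I_r$ is
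\begin{multline*}
t_1+\hbar\Big(\#\{u\in I_{r+1}:u<v\}-\#\{u\in I_r:u<v\}-\mathbf{1}_{r<0}\Big)\\
-\hbar\Big(\#\{u\in I_{r-1}:u>v\}-\#\{u\in I_r:u>v\}\Big)\,.
\end{multline*}
The first bracket vanishes. The second is 1 if the last box of $I_r$ has a box below it, and is 0 otherwise. So the coefficient is $s_r$.

The functions $G_{ab}$ are analytic at $p=0$, with values
\begin{equation}\label{G0}
G_{ab}|_{p=0}=\begin{cases}1&\cc(b)\geq\cc(a)\,,\\(1-\eta_b/\eta_a)^{-1}&\cc(b)=\cc(a)-1\,,\\0&\cc(b)\leq\cc(a)-2\,.\end{cases}
\end{equation}
The hook of $v$ meets $a_v+l_v+1$ consecutive diagonals. Their last boxes form a rim hook with $l_v$ vertical steps, so exactly $l_v$ of the corresponding $s_r$ equal $-t_2$.
\end{proof}

Let $F^0(\zeta)$ be obtained from $F$ by replacing $1-\eta_v/\eta_u$ by $\zeta_v-\zeta_u$ and $1-\eta_v$ by $\zeta_v$. Define
\[
W^0_\lambda=-\sum_v\zeta_v+\log F^0(\zeta)\,.
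\]
Up to a constant, $W^0_\lambda$ is the limit of $-W_\lambda/\hbar$ as $\hbar/t_1\to0$ in the coordinates $\xi=-\hbar\zeta/t_1$.

\begin{lem}\label{Lconcave}
Each of $W_\lambda$ and $W^0_\lambda$ has negative definite Hessian on $\mathcal{C}$ and attains its maximum at a unique point of $\mathcal{C}$.
\end{lem}

\begin{proof}
On $\mathcal{C}$, the coordinates of adjacent diagonals interlace. Up to an affine function,
\[
-\log F=\sum_r\Phi(I_r,I_{r+1})-\sum_{v\in I_0}\log\sinh(\xi_v/2)\,,
\]
where $\Phi$ is the function of Lemma \ref{LA1} in the Appendix. By that lemma, all terms are convex. A vector in the kernel of the Hessian has equal components along adjacent diagonals and vanishes on $I_0$, so it is zero.

Set $\eta_{i,j}=1$ if $i=0$ or $j=0$. Then $F=\prod_vF_v$, where for $v=(i,j)$ and $k=\min(i,j)$,
\begin{equation}\label{Fv}
F_v=\frac{\prod_{m=0}^{k-1}(1-\eta_v/\eta_{i-m,j-m-1})(1-\eta_v/\eta_{i-m-1,j-m})}{(1-\eta_v)\prod_{m=0}^{k-2}(1-\eta_v/\eta_{i-m-1,j-m-1})^2}\,.
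\end{equation}
For $m\leq k-2$, each of the two numerator factors is at most $1-\eta_v/\eta_{i-m-1,j-m-1}$. For $m=k-1$, each is at most $1-\eta_v$. Hence $F_v\leq1-\eta_v$, and $W_\lambda\to-\infty$ at infinity.

At a boundary point of $\mathcal{C}$, choose a minimal box $v=(i,j)$ for which $\eta_v=\eta_u$ with $u=(i,j-1)$ or $u=(i-1,j)$. If $k=1$, then $F_v\to0$ directly from \eqref{Fv}. If $k\geq2$, minimality gives $\eta_u<\eta_{i-1,j-1}$, so the ratio with $m=0$ in \eqref{Fv} tends to 0. Thus $W_\lambda\to-\infty$ at the boundary, and the maximum exists. The same argument applies to $W^0_\lambda$, with the bound $F^0_v\leq\zeta_v$.
\end{proof}

By the implicit function theorem, the maximum of $W_\lambda$ deforms to a nondegenerate critical point $y^\lambda$ of $W$ for small $p$. Together with Lemma \ref{Llimit}, this proves Proposition \ref{Pzero}(i).

\subsection{A Selberg type integral}
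We recall \cite[Theorem 1.2(a)]{Ok}. Let
\[
\varphi(k;m)=\prod_{i=0}^{k-1}\frac{1-\mathfrak{q}^i\mathfrak{t}^{m+1}}{1-\mathfrak{q}^{i+1}\mathfrak{t}^m}\,.
\]
A reverse plane partition $\pi$ of shape $\lambda$ is a filling by nonnegative integers which weakly increases along rows and columns. Set $\pi_{i,j}=0$ if $i\leq0$ or $j\leq0$, and define
\[
\mathsf{wt}(\pi)=\prod_{(i,j)\in\lambda}\prod_{m\geq0}\frac{\varphi(\pi_{i,j}-\pi_{i-m,j-m-1};m)\,\varphi(\pi_{i,j}-\pi_{i-m-1,j-m};m)}{\varphi(\pi_{i,j}-\pi_{i-m,j-m};m)\,\varphi(\pi_{i,j}-\pi_{i-m-1,j-m-1};m)}\,.
\]
Let $\mathbf{z}[v]$ be the product of variables $z_{\cc(u)}$ over the hook of $v$. Then
\begin{equation}\label{okada}
\sum_\pi\mathsf{wt}(\pi)\prod_vz_{\cc(v)}^{\pi_v}=\prod_{v\in\lambda}\frac{(\mathfrak{t}\,\mathbf{z}[v];\mathfrak{q})_\infty}{(\mathbf{z}[v];\mathfrak{q})_\infty}\,.
\end{equation}

\begin{lem}\label{Lselberg}
Let $N$ be a positive integer and $z=-\hbar/N$. Then
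\[
\int_{\mathcal{C}}e^{W_\lambda/z}\,d\xi=\prod_{v\in\lambda}\frac{\Gamma(w_v/z)\,\Gamma(1-\hbar/z)}{\Gamma(1-w'_v/z)}\,.
\]
\end{lem}

\begin{proof}
In \eqref{okada}, take $0<\mathfrak{q}<1$, $\mathfrak{t}=\mathfrak{q}^{N+1}$, and $z_r=\mathfrak{q}^{s_r/z}$. Then
\[
\varphi(k;m)=\frac{g(k;m)}{g(0;m)}\,,\qquad g(k;m)=\prod_{i=1}^N\big(1-\mathfrak{q}^{\,k+m(N+1)+i}\big)\,.
\]
In the weight of the box $(i,j)$, the factors with $m\geq\min(i,j)$ cancel. So $g(0;0)^n\,\mathsf{wt}(\pi)$ is a product of ratios of values of $g$, arranged as in \eqref{Fv} with $\eta_v=\mathfrak{q}^{\pi_v}$. The function $g$ is at most 1 and increases in both arguments. The pairing of factors used after \eqref{Fv} therefore shows
\[
0<g(0;0)^n\,\mathsf{wt}(\pi)\leq1\,.
\]
As $\mathfrak{q}\to1$ and $\mathfrak{q}^{\pi_v}\to e^{-\xi_v}$ with $\xi\in\mathcal{C}$, this quantity tends to $F^N$.

Multiply \eqref{okada} by $(1-\mathfrak{q})^ng(0;0)^n$. The left side is a Riemann sum, which tends to the stated integral by dominated convergence. By Lemma \ref{Llimit}, $\mathbf{z}[v]=\mathfrak{q}^{w_v/z}$. So the right side tends to $\prod_v\big(N!/\prod_{i=0}^N(w_v/z+i)\big)$, which is the stated product.
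\end{proof}

\subsection{Proof of Proposition \ref{Pzero}(ii)}
Let $N\to\infty$ in Lemma \ref{Lselberg}. By Lemma \ref{Lconcave} and Laplace's method, the integral has the expansion
\[
e^{\max W_\lambda/z}\,(2\pi z)^{n/2}\,\Big(\det H(y^\lambda)^{-1/2}\,\sJ_{y^\lambda}(1;z)\Big)\Big|_{p=0}\,.
\]
We have $w_v>0$, $w'_v<0$, and $w_v+w'_v=\hbar$. By Stirling's formula and $\sS(-x)=\sS(x)^{-1}$, the product of Gamma functions has the expansion
\[
e^{C/z}\,(2\pi z)^{n/2}\prod_{v\in\lambda}\Big(\frac{\hbar}{w_vw'_v}\Big)^{1/2}\frac{\sS(z/w_v)\,\sS(z/w'_v)}{\sS(z/\hbar)}
\]
for a constant $C$. Comparison of the two expansions proves the claim. \qed

\subsection{Proof of Proposition \ref{Pzero}(iii)}
By homogeneity, we may take $t_1=1$. As $\hbar\to0$, the maximum of $W_\lambda$ converges in the coordinates $\zeta$ to the maximum of $W^0_\lambda$, by Lemma \ref{Lconcave} and the implicit function theorem. We will show
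\begin{equation}\label{label}
\lim_{\hbar\to0}\ \sum_\mu m^{\ell(\mu)}f_\mu(y^\lambda)\big|_{p=0}=\prod_{v\in\lambda}\big(m+\cc(v)\big)\,.
\end{equation}
A partition is determined by its multiset of contents, and $\Part(n)$ is finite. So \eqref{label} and \eqref{chern} imply (iii) for $\hbar$ close to 0.

By \eqref{G0}, $\hbar G_{ab}$ tends to $(\zeta_a-\zeta_b)^{-1}$ if $\cc(b)=\cc(a)-1$, and the other $G_{ab}$ are bounded. A $k$-cycle in \eqref{fmu} carries the factor $\hbar^{k-1}$. It survives in the limit only if it descends through $k$ consecutive diagonals before closing up. A decomposition of the boxes into such chains is the same as a choice of partial matching between $I_r$ and $I_{r-1}$ for every $r$. In the notation of Lemma \ref{LA2}, the left side of \eqref{label} is therefore
\[
m^n\prod_r\det\big(1+m^{-1}\mathsf{Z}(I_r,I_{r-1})\big)\,.
\]

For $r\neq0$, the critical equations of $W^0_\lambda$ at the boxes of $I_r$ say exactly that
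\[
\mathsf{Z}(I_r,I_{r-1})+\mathsf{Z}(I_r,I_{r+1})^{T}=1\,.
\]
For $r\geq1$, let $\Sigma_r$ be the multiset of eigenvalues of $\mathsf{Z}(I_r,I_{r-1})$. By Lemma \ref{LA2}, the matrices $-\mathsf{Z}(I_r,I_{r+1})$ and $\mathsf{Z}(I_{r+1},I_r)$ have the same nonzero eigenvalues. Hence $\Sigma_r-1$ is the union of $\Sigma_{r+1}$ and $|I_r|-|I_{r+1}|$ zeros. Descending induction gives $\Sigma_r=\{a_v+1:v\in I_r\}$. The union of these multisets over $r\geq1$ is the multiset of positive contents of $\lambda$.

In the same way, for $r\leq-1$, the eigenvalues of $\mathsf{Z}(I_r,I_{r+1})$ are $\{l_v+1:v\in I_r\}$. Their negatives are the nonzero eigenvalues of $\mathsf{Z}(I_{r+1},I_r)$, and they account for the negative contents. This proves \eqref{label}. \qed

\section{Completeness of the critical points}\label{sComplete}

\subsection{Overview}
We keep the choice of $t_1,t_2$ from Proposition \ref{Pzero} and work over an algebraic closure of $\RR((p))$. The points $y^\lambda$ lie in distinct $S_n$-orbits by Proposition \ref{Pzero}(i).

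\begin{prop}\label{Pcomplete}
Every critical point of $W$ in $U$ lies in the orbit of some $y^\lambda$.
\end{prop}

We will construct a kernel of rank at most $|\Part(n)|$ for which distinct critical orbits are orthogonal.

\subsection{The kernel}
Form a graph on the vertices $0,1,\ldots,n$ as follows.
\begin{enumerate}
\item[$\bullet$] Distinct $a,b\geq1$ are joined by three edges $e=(a,b,r)=(b,a,-r)$, where $r\in\{-1,0,1\}$. We set $m_e=2$ for $r=0$ and $m_e=-1$ otherwise.
\item[$\bullet$] Every $a\geq1$ is joined to 0 by one edge $e=(a,0,0)$, with $m_e=-1$.
\end{enumerate}
With $y_0=1$, we have, up to a function of $p$,
\[
W=t_1\sum_{a\geq1}\log y_a+\hbar\sum_em_e\log(y_a-p^ry_b)\,.
\]
For $y,y'\in U$, give the edge $e=(a,b,r)$ the weight
\[
\omega_e=\frac{m_e\,p^r\,y_ay_b}{(y_a-p^ry_b)(y'_a-p^ry'_b)}\,,
\]
which does not depend on the orientation. Let $\Lambda(y,y')$ be the weighted Laplacian with the row and column of 0 deleted. Define
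\[
\sK(y,y')=\sum_{\sigma\in S_n}\det\Lambda(y,\sigma y')\ \in\ \mathcal{O}(U)\otimes\mathcal{O}(U)\,.
\]

Subtracting the contributions of each edge, we find
\[
\theta_aW(y)-\theta_aW(y')=\hbar\sum_{b\geq1}\Lambda_{ab}(y,y')\Big(\frac{y'_b}{y_b}-1\Big)\,.
\]
So $H(y)=\hbar\Lambda(y,y)$, and $\det\Lambda(y,y')=0$ for distinct critical points. For critical $y$ and $y'$, we obtain
\begin{equation}\label{orth}
\sK(y,y)=\hbar^{-n}\det H(y)\,,\qquad\sK(y,y')=0\ \text{ if }\ y'\notin S_ny\,.
\end{equation}

\begin{lem}\label{Lrank}
The tensor $\sK$ has rank at most $|\Part(n)|$.
\end{lem}

\begin{proof}
By the matrix-tree theorem, $\det\Lambda$ is the sum of $\prod_e\omega_e$ over the spanning trees. A spanning tree determines integers $r_a$, with $r_0=0$, for which all its edges have the form $(a,b,r_a-r_b)$. Put
\[
\xi_a=p^{r_a}/y_a\,,\qquad\xi'_a=y'_a/p^{r_a}\,,\qquad A_{a0}=\delta_{r_a,0}\,,\qquad A_{ab}=\delta_{|r_a-r_b|,1}-2\delta_{r_a,r_b}\quad(b\geq1)\,.
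\]
Then
\[
\det\Lambda=\sum_{r\in\mathbb{Z}^n}\sum_T\prod_{a=1}^n\frac{A_{a,T(a)}}{(\xi_a-\xi_{T(a)})(\xi'_a-\xi'_{T(a)})}\,,
\]
where $T$ runs over the trees on $\{0,\ldots,n\}$ rooted at 0, and $T(a)$ is the parent of $a$.

For an ordering $\mathbf{a}=(a_1,\ldots,a_n)$ of $\{1,\ldots,n\}$, let $\Theta_{\mathbf{a}}(\xi)=\prod_k(\xi_{a_k}-\xi_{a_{k-1}})^{-1}$, where $a_0=0$. The product $\prod_a(\xi_a-\xi_{T(a)})^{-1}$ is the sum of $\Theta_{\mathbf{a}}(\xi)$ over the orderings in which parents precede their children. Indeed, the sum over the positions of a leaf after its parent telescopes, and we conclude by induction. Hence
\begin{equation}\label{KLT}
\det\Lambda=\sum_r\sum_{\mathbf{a},\mathbf{b}}\Theta_{\mathbf{a}}(\xi)\,\Theta_{\mathbf{b}}(\xi')\prod_{a=1}^n\Big(A_{a0}+\sum_{\substack{b\text{ precedes }a\\\text{in both }\mathbf{a}\text{ and }\mathbf{b}}}A_{ab}\Big)\,.
\end{equation}

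Now consider the vector space with the partitions as an orthonormal basis. Let $\mathsf{f}_r$ add a box of content $r$ (with result zero if this is impossible), and let $\mathsf{e}_r$ be the adjoint. Then $[\mathsf{e}_r,\mathsf{f}_{r'}]$ vanishes for $r\neq r'$, and $[\mathsf{e}_r,\mathsf{f}_r]$ acts on a partition by $\delta_{r,0}+|I_{r-1}|+|I_{r+1}|-2|I_r|$. For a word $\mathbf{i}\in\mathbb{Z}^n$, let $v_{\mathbf{i}}=\mathsf{f}_{i_n}\cdots\mathsf{f}_{i_1}\emptyset$. Move $\mathsf{f}_{i_n}$ across the pairing, commute $\mathsf{e}_{i_n}$ to the right, and repeat. The result is
\[
(v_{\mathbf{i}},v_{\mathbf{j}})=\sum_{\substack{\pi\in S_n\\j_{\pi(k)}=i_k}}\ \prod_{k=1}^n\Big(\delta_{i_k,0}+\sum_{\substack{l<k\\\pi(l)<\pi(k)}}\big(\delta_{|i_k-i_l|,1}-2\delta_{i_k,i_l}\big)\Big)\,.
\]
In \eqref{KLT}, set $i_k=r_{a_k}$ and $j_k=r_{b_k}$, and define $\pi$ by $b_{\pi(k)}=a_k$. Symmetrization in $y'$ makes the ordering of the variables $y'$ independent of $\pi$. We obtain $\sK(y,y')=(v(y),v'(y'))$, where, with $i_0=j_0=a_0=b_0=0$,
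\[
v(y)=\sum_{\mathbf{a},\mathbf{i}}\prod_{k=1}^n\Big(\frac{p^{i_k}}{y_{a_k}}-\frac{p^{i_{k-1}}}{y_{a_{k-1}}}\Big)^{-1}v_{\mathbf{i}}\,,\qquad
v'(y')=\sum_{\mathbf{b},\mathbf{j}}\prod_{k=1}^n\Big(\frac{y'_{b_k}}{p^{j_k}}-\frac{y'_{b_{k-1}}}{p^{j_{k-1}}}\Big)^{-1}v_{\mathbf{j}}\,.
\]
These are rational functions with values in the span of $\Part(n)$. The rank of a tensor does not change when $\mathcal{O}(U)$ is enlarged to its fraction field.
\end{proof}

\begin{lem}\label{Lnonzero}
If $y'$ is a critical point, then $\sK(y,y')$ is not identically zero in $y$.
\end{lem}

\begin{proof}
Let $y_1\to0$, then $y_2\to0$, and so on. As $y_a\to0$, an edge $e=(a,b,r)$ satisfies $\omega_e/y_a\to-m_e/(y'_a-p^ry'_b)$. To leading order, $\det\Lambda$ is the sum of the weights at the vertex $a$ times the determinant for the graph with $a$ removed. For $a,b\geq1$, let
\[
\beta_{ab}=\sum_{e=(a,b,r)}\frac{m_e\,y'_a}{y'_a-p^ry'_b}\,.
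\]
Then $\beta_{ab}=-\beta_{ba}$, since the three $m_e$ sum to zero. The critical equations at $y'$ give
\[
\lim\frac{\sK(y,y')}{y_1\cdots y_n}=\frac{1}{\hbar^n\,y'_1\cdots y'_n}\sum_{\sigma\in S_n}\prod_{a=1}^n\Big(t_1+\hbar\sum_{1\leq b<a}\beta_{\sigma a,\sigma b}\Big)\,.
\]
For any antisymmetric $\beta$, the sum equals $n!\,t_1^n$. This follows by induction after fixing $\sigma(n)$, because $\sum_a(t_1+\hbar\sum_{b\neq a}\beta_{ab})=nt_1$.
\end{proof}

\subsection{Proof of Proposition \ref{Pcomplete}}
By Lemma \ref{Lrank}, we can write
\[
\sK(y,y')=\sum_{i=1}^{|\Part(n)|}A_i(y)B_i(y')
\]
with regular functions $A_i,B_i$. By \eqref{orth}, the matrix $\sK(y^\lambda,y^\nu)$ is diagonal and invertible. So the matrix $A_i(y^\lambda)$ is invertible. If a critical point $y'$ lies in none of the orbits, then $\sK(y^\lambda,y')=0$ for all $\lambda$. Hence all $B_i(y')$ vanish, which contradicts Lemma \ref{Lnonzero}. \qed

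\section{Evaluation of the $\sR$-matrix}\label{sProofs}

\subsection{The closed formula}
Extend $\KK\subset\RR((p))$ to an embedding of algebraic closures. By Propositions \ref{Pzero} and \ref{Pcomplete}, the map $\lambda\mapsto y^\lambda$ is a bijection from $\Part(n)$ to $\Crit$, and all critical points are nondegenerate.

\begin{prop}\label{PR}
For all $\lambda\in\Part(n)$ and $\gamma\in V$, we have
\[
\Delta_\lambda=\Delta(y^\lambda)\,,\qquad\sR_\lambda(\gamma;z)=\sS(z/\hbar)^n\,\sJ_{y^\lambda}(f_\gamma;z)\,.
\]
\end{prop}

\begin{proof}
Consider the two linear forms
\[
\Psi(\gamma)=\Big(\frac{\Delta_\lambda}{\prod_vw_vw'_v}\Big)^{-1/2}\sR_\lambda(\gamma;z)\,,\qquad
\Psi'(\gamma)=\Big(\frac{\Delta(y^\lambda)}{\prod_vw_vw'_v}\Big)^{-1/2}\sI_{y^\lambda}(f_\gamma;z)\,.
\]
The square roots are taken in $1+p\,\RR[[p]]$, which is possible by Proposition \ref{Pzero}(ii). Let $e'=-(\partial W)(y^\lambda)$. By Proposition \ref{PQDE}, \eqref{exact}, and \eqref{GM},
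\[
(e'-z\partial)\Psi'=\Psi'\circ\mathsf{M}_D\,.
\]
At $z=0$, we see that $\gamma\mapsto f_\gamma(y^\lambda)$ is an eigenvector of the transpose of $\mathsf{M}_D$ which takes the value 1 on the unit. Since the eigenvalues of $\mathsf{M}_D$ are distinct, it is the coordinate form $\epsilon_\nu^*$ dual to one of the idempotents, and $e'=e_\nu$. At $p=0$, the form $\epsilon^*_\nu$ is restriction to the fixed point $\nu$. By Proposition \ref{Pzero}(iii), $\nu=\lambda$.

By Theorem B(ii), $\Psi$ and $\Psi'$ now solve the same equation
\begin{equation}\label{ODE}
(e_\lambda-z\partial)\Psi=\Psi\circ\mathsf{M}_D\,.
\end{equation}
Consider any solution of \eqref{ODE} with coefficients in $\RR((p))[[z]]$. Its lowest nonzero coefficient in $z$ has the form $h\,\epsilon^*_\lambda$. The next order of \eqref{ODE}, evaluated on $\epsilon_\lambda$, is the equation
\[
\partial h+h\cdot(\partial\epsilon^*_\lambda)(\epsilon_\lambda)=0\,,
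\]
which determines $h$ up to a real constant. By successively subtracting constant multiples of $z^k\Psi$, we find that every solution lies in $\RR[[z]]\cdot\Psi$. So $\Psi'=C(z)\Psi$.

Evaluate at $\gamma=1$ and $p=0$. Theorem B(iii) and Proposition \ref{Pzero}(ii) give $C(z)=1$. Evaluation at $\gamma=1$ and $z=0$ then gives $\Delta_\lambda=\Delta(y^\lambda)$, and the formula for $\sR_\lambda$ follows.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
At $z=0$, Proposition \ref{PR} says
\[
\gamma=\sum_\lambda f_\gamma(y^\lambda)\,\epsilon_\lambda\,,\qquad\langle\epsilon_\lambda|\epsilon_\lambda\rangle=\Delta(y^\lambda)^{-1}\,,
\]
which proves Theorem \ref{T1}. Since $\sR$ is symplectic, the numerator of $\mathsf{E}_{y,y'}$ is divisible by $z+z'$. Formula \eqref{main} is obtained by inserting Proposition \ref{PR} in Theorem B(i). Both sides of \eqref{main} are defined over $\QQ(t_1,t_2)$. As the real values of $t_1,t_2$ are algebraically independent, the identity holds for indeterminate $t_1,t_2$. \qed

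\subsection{Proof of Theorem \ref{T3}}
The term $k=1$ of \eqref{J} gives
\[
\sI_y(f;z)=f+z\,(\mathcal{L}f+\mathsf{b}_1f)+O(z^2)\,,\qquad\mathsf{b}_1=\mathsf{a}+\frac{n}{12\hbar}\,.
\]
There are two stable graphs of genus 1 with one leg. Since $\psi_1$ and $\kappa_1$ both have integral $\frac1{24}$ over $\Mbar_{1,1}$, the graph without edges contributes $\frac1{24}\mathcal{L}f_\mu(y)$. We have $\sum_\nu\mathsf{g}^\nu f_\nu(y)^2=\Delta(y)$, because the numerator of $\mathsf{E}_{y,y}$ has no constant term. Hence $\mathsf{E}_{y,y}(0,0)=-\Delta(y)\,\mathsf{r}(y)$, and the graph with a loop contributes $-\frac12\mathsf{r}(y)f_\mu(y)$. \qed

\subsection{Proof of Theorem \ref{T4}}
The moduli space of stable maps is proper over the affine variety $\CC^{2n}/S_n$. The equivariant Borel-Moore homology of $\CC^{2n}/S_n$ is generated by the fundamental class, whose integral is $1/(n!\,(t_1t_2)^n)$. So every $q$-coefficient of $\Omega_{g,r}$ has coefficients in $(t_1t_2)^{-n}\QQ[t_1,t_2]$. The virtual dimension does not depend on $d$, so only finitely many monomials occur:
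\[
\Omega_{g,r}(\mu^1,\ldots,\mu^r)=\sum_{i,j}t_1^it_2^j\,\Omega_{ij}(q)\,.
\]
By Theorem \ref{T2} and specialization of $(t_1,t_2)$ at sufficiently many rational points, every $\Omega_{ij}$ is rational in $q$. It is regular at $q=0$.

Let $p_0\in\CC^*$ satisfy $p_0^k\neq1$ for $1\leq k\leq n$. We must show that $\Omega_{ij}$ is regular at $p=p_0$. For $\lambda\in\Part(n)$, substitute
\[
y_v=p^{\cc(v)}\exp(\hbar\zeta_v/t_1)\,.
\]
The contents of $\lambda$ differ by at most $n-1$. So a factor $y_a-p^ry_b$ with $|r|\leq1$ vanishes at $(p,\hbar)=(p_0,0)$ only if $\cc(a)=\cc(b)+r$. Similarly, $1-y_v$ vanishes only if $\cc(v)=0$. Up to terms independent of $\zeta$, we obtain
\[
-W/\hbar=W^0_\lambda(\zeta)+O(\hbar)\,,
\]
holomorphically for $(t_1,\hbar,p)$ near $(1,0,p_0)$ and $\zeta$ near the maximum of $W_\lambda^0$.

By Lemma \ref{Lconcave}, this maximum deforms to a holomorphic family of critical points of $W$. For small $\hbar\neq0$, they lie in $U$ and are nondegenerate. For general parameters, the families for different $\lambda$ lie in different orbits, so they exhaust $\Crit$ by Theorem \ref{T1}. Every term of \eqref{main} is holomorphic along these families when $\hbar\neq0$. Thus $\Omega_{g,r}$ is regular at $p_0$ for an open set of values of $(t_1,t_2)$, and so is every $\Omega_{ij}$. \qed

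\section{Calculations}

The following examples check the signs and normalizations against the values given in \cite{ILPT}.

\vspace{8pt}
\noindent$\bullet$ For $n=1$, the critical point is $y=-t_1/t_2$. We find
\[
\Delta=t_1t_2\,,\qquad\mathsf{a}=\frac1{12}\Big(\frac{\hbar}{t_1t_2}-\frac1\hbar\Big)\,.
\]
Theorem \ref{T3} gives $\langle(1)\rangle_1=-\frac{\hbar}{24\,t_1t_2}$.

\vspace{8pt}
\noindent$\bullet$ For $n=2$, the critical equations imply that $e=-f_{(2)}$ satisfies
\[
e^2-\hbar\,\frac{q+1}{q-1}\,e+t_1t_2=0\,,\qquad\Delta=2t_1t_2\,(t_1t_2-e^2)\,.
\]
The first polynomial is the characteristic polynomial of $\mathsf{M}_D$. At $t_1=t_2=1$ and $q=9$, direct differentiation of \eqref{W} and \eqref{fmu} at the two critical orbits yields:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
(y-y_1)(y-y_2)&f_{(2)}&\Delta&\mathcal{L}f_{(2)}&\mathsf{a}&\mathsf{r}\\\hline
y^2-\frac43y+1&-2&-6&\frac12&\frac{17}{48}&\frac5{48}\\
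y^2+\frac{16}3y+1&-\frac12&\frac32&\frac18&\frac7{48}&\frac5{16}
\end{array}
\]
Theorem \ref{T3} gives $\langle(1,1)\rangle_1=-\frac5{24}$ and $\langle(2)\rangle_1=\frac5{24}$. These agree with the known series
\[
\langle(1,1)\rangle_1=-\frac{5\hbar}{48\,t_1t_2}\,,\qquad\langle(2)\rangle_1=\frac{\hbar^2}{24\,t_1t_2}\cdot\frac{q+1}{q-1}\,.
\]

\appendix

\section{On Cauchy determinants}

Let $\mathsf{s}(x)$ be either $\sinh(x/2)$ or $x$. For disjoint finite index sets $I$ and $J$, define
\[
\Phi(I,J)=\sum_{\{a,a'\}\subset I}\log|\mathsf{s}(\xi_a-\xi_{a'})|+\sum_{\{b,b'\}\subset J}\log|\mathsf{s}(\xi_b-\xi_{b'})|-\sum_{a\in I,\,b\in J}\log|\mathsf{s}(\xi_a-\xi_b)|\,.
\]

\begin{lem}\label{LA1}
If the real numbers $(\xi_a)_{a\in I}$ and $(\xi_b)_{b\in J}$ strictly interlace, the Hessian of $\Phi(I,J)$ is positive semidefinite. Its kernel consists of the simultaneous translations of all variables.
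\end{lem}

\begin{proof}
Suppose first that $|I|=|J|$ and that the smallest variable belongs to $I$. Then $\Phi=\log|\det C|$ for the Cauchy matrix $C_{ab}=1/\mathsf{s}(\xi_a-\xi_b)$. Let $x=e^\xi$ or $x=\xi$, according to the choice of $\mathsf{s}$. By interlacing,
\[
\frac{\prod_{b\in J}(x-x_b)}{\prod_{a\in I}(x-x_a)}=1-\sum_{a\in I}\frac{\beta_a}{x-x_a}
\]
with all $\beta_a>0$. Subtracting the values at $x_b$ and $x_{b'}$ shows that the columns of the matrix $\sqrt{\beta_a}/(x_a-x_b)$ are orthogonal. After normalizing them, we obtain an orthogonal matrix $O$, with nonzero entries, which differs from $C$ by rescaling rows and columns.

Move the variables along a line. Let $\delta_{ab}$ be the velocity of $\xi_a-\xi_b$, and let $M_{ab}=O_{ab}\,\delta_{ab}\,\mathsf{s}'/\mathsf{s}$, where $\mathsf{s}$ is evaluated at $\xi_a-\xi_b$. Then
\begin{align*}
\ddot\Phi=\tr(C^{-1}\ddot C)-\tr\big((C^{-1}\dot C)^2\big)
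&=\sum_{a,b}O_{ab}^2\,\delta_{ab}^2\,\frac{2\mathsf{s}'^2-\mathsf{s}\mathsf{s}''}{\mathsf{s}^2}-\tr\big((O^TM)^2\big)\\
&\geq\sum_{a,b}O_{ab}^2\,\delta_{ab}^2\,\frac{\mathsf{s}'^2-\mathsf{s}\mathsf{s}''}{\mathsf{s}^2}\,,
\end{align*}
since $\tr((O^TM)^2)\leq\sum M_{ab}^2$. The quantity $\mathsf{s}'^2-\mathsf{s}\mathsf{s}''$ is a positive constant, so the claim follows.

If $|I|=|J|+1$, add to $J$ a stationary variable and let it tend to $+\infty$. Its contribution to $\ddot\Phi$ tends to 0. The ratios $\beta_a/\beta_{a'}$ have positive limits, and hence so do the $O_{ab}^2$ for the original indices. The inequality passes to the limit.
\end{proof}

For distinct numbers $\zeta_a$ indexed by $I\cup J$, let $\mathsf{Z}(I,J)$ be the $I\times I$ matrix with entries
\[
\mathsf{Z}_{aa'}=\frac{1}{\zeta_a-\zeta_{a'}}\quad(a\neq a')\,,\qquad
\mathsf{Z}_{aa}=\sum_{b\in J}\frac{1}{\zeta_a-\zeta_b}-\sum_{a'\in I\setminus a}\frac{1}{\zeta_a-\zeta_{a'}}\,.
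\]
The following identity is known in the theory of the Gaudin model, see \cite{FS}. We include a proof.

\begin{lem}\label{LA2}
Summing over all partial matchings $M\subset I\times J$, we have
\[
\sum_M\prod_{(a,b)\in M}\frac{\varepsilon}{\zeta_a-\zeta_b}=\det\big(1+\varepsilon\,\mathsf{Z}(I,J)\big)=\det\big(1-\varepsilon\,\mathsf{Z}(J,I)\big)\,.
\]
\end{lem}

\begin{proof}
The second equality follows from the first by exchanging $I$ and $J$. If $J$ is empty, $-\mathsf{Z}^T$ is the matrix of $\frac{d}{dx}$ in the basis $\prod_{a'\neq a}(x-\zeta_{a'})$ of polynomials of degree less than $|I|$. So $\mathsf{Z}$ is nilpotent and both sides equal 1.

Otherwise, view both sides as functions of $\zeta_b$ for some $b\in J$. Each has at most simple poles, located at the $\zeta_a$ with $a\in I$. For each side, the polar part at $\zeta_a$ is $\varepsilon/(\zeta_a-\zeta_b)$ times the same side for $(I\setminus a,J\setminus b)$, and the value at infinity is the same side for $(I,J\setminus b)$. We conclude by induction on $|J|$.
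\end{proof}

\end{document}
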